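# Extinction for the Sobolev critical fast diffusion equation in bounded domains at arbitrary energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for the Sobolev critical fast diffusion equation with zero Dirichlet data, for all bounded nonnegative initial data on every smooth bounded domain. The rescaled solution converges in relative error either to a steady state or to a sum of separated bubbles of comparable size. In particular, the bubble towers conjectured by Sire, Wei and Zheng do not exist. On star-shaped domains and on generic domains there are exactly two bubbling rates: that of Galaktionov and King, and a new one. On these domains we also determine exactly which configurations of concentration points occur.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain. Put $p=\frac{n+2}{n-2}$, $q=p+1$ and $\alpha=\frac{n-2}2$. We consider
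$$\partial_\tau u^p=\Delta u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad u(0)=u_0,\tag{1.1}$$
where $u_0\in L^\infty(\Omega)$ is nonnegative and not identically zero. The solution vanishes at a finite time $T$. The rescaling
$$v(x,t)=\Big(\frac{n+2}{4(T-\tau)}\Big)^{\frac{n-2}4}u(x,\tau),\qquad t=\frac{n+2}4\log\frac T{T-\tau}\tag{1.2}$$
gives the Yamabe flow $\partial_tv^p=\Delta v+v^p$. The problem is to describe $v$ as $t\to\infty$.

The standard bubbles, which solve $-\Delta U=U^p$, are
$$U(y)=\frac{(n(n-2))^{\alpha/2}}{(1+|y|^2)^{\alpha}},\qquad U_{a,\lambda}(x)=\lambda^{-\alpha}U\Big(\frac{x-a}\lambda\Big).$$
Set $A=\int U^p$, $V_*=\int U^q$ and $\kappa=p\alpha^2V_*/(n+1)$. Let $\Gamma$ be the fundamental solution of $-\Delta$, and let $G(x,y)=\Gamma(x-y)-H(x,y)$ be the Dirichlet Green function. Write $Gg=\int_\Omega G(\cdot,y)g(y)\,dy$ and $PU_{a,\lambda}=G(U_{a,\lambda}^p)$.

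Let $\Omega_k$ be the set of $k$-tuples of distinct points of $\Omega$. For $a\in\Omega_k$ and $m\in\mathbb R^k$ define, as in [BLR],
$$M_{ii}(a)=H(a_i,a_i),\qquad M_{il}(a)=-G(a_i,a_l)\ \ (i\ne l),\qquad W(m,a)=\tfrac12\,m\cdot M(a)m .$$
By the Perron–Frobenius theorem, the least eigenvalue $\rho(a)$ of $M(a)$ is simple and has a positive unit eigenvector $e(a)$. Both are smooth in $a$. We call $a$ *exceptional* if $\rho(a)=0$ and $\nabla\rho(a)=0$.

### Previous results

For subcritical exponents, $v$ converges to a steady state [BH, FS, BGV, BF]. For the critical exponent the following is known.

- Galaktionov and King [GK] derived the concentration scale $t^{-1/(n-2)}$ for radial solutions in a ball.
- Sire, Wei and Zheng [SWZ] constructed solutions concentrating at this rate at any configuration with $\rho>0$. They conjectured that bubble towers also exist.
- Jin and Xiong [JX2] proved convergence to a steady state when $n\ge4$ and a Brezis–Nirenberg term is added. For (1.1) they obtained a bubble decomposition along subsequences of times. That decomposition allows towers, clusters, and bubbles on top of a steady state.
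- The best previous classification is [JX3]. It assumes that the Sobolev quotient of $u_0$ does not exceed that of two bubbles. It shows that $v$ then converges to a steady state or to one bubble of scale $\asymp t^{-1/(n-2)}$.

There are two related recent works. Jin, Xiong and Zhou [JXZ] proved Łojasiewicz–Simon inequalities near bubbling configurations. Kim and Merle [KM] classified certain multi-bubble dynamics for the energy-critical heat equation on $\mathbb R^n$, $n\ge7$, assuming non-collision along a sequence of times. They found that a degenerate interaction matrix changes the rate.

### New results

We make no assumption on energy, symmetry or separation.

**Theorem 1 (resolution).** *For every solution of (1.1), exactly one of the following holds.*

**(S)** *There is a positive solution $S$ of $-\Delta S=S^p$, $S|_{\partial\Omega}=0$, such that $v(t)/S\to1$ uniformly in $\Omega$.*

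**(B)** *There are $k\ge1$, $c>0$ and $C^1$ functions $a_i(t)\in\Omega$, $\mu_i(t)>0$, defined for large $t$, such that $\mu_i\to0$,*
$$\operatorname{dist}(a_i,\partial\Omega)\ge c,\qquad |a_i-a_l|\ge c,\qquad \mu_i/\mu_l\ge c\qquad(i\ne l),$$
*and*
$$\Big\|\frac{v(t)}{\sum_{i=1}^kPU_{a_i(t),\mu_i(t)}}-1\Big\|_{L^\infty(\Omega)}\to0 .$$

So nonnegative solutions have no towers, no clusters, and no bubbles on top of a steady state. This disproves the conjecture of [SWZ].

**Theorem 2 (rates).** *In case (B), exactly one of the following holds. In (I) and (II) we write $z_i=A\ell_i^\alpha$, and the stated equations determine the constants $\ell_i>0$.*

**(I)** *$a(t)\to a^*$ with $\rho(a^*)>0$, and $t^{1/(n-2)}\mu_i(t)\to\ell_i$, where $z_i(M(a^*)z)_i=\kappa/(2\alpha^2)$ for all $i$.*

**(II)** *$a(t)\to a^*$ with $\rho(a^*)=0$ and $\nabla\rho(a^*)\ne0$, and $t^{1/(n-1)}\mu_i(t)\to\ell_i$, where*
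$$M(a^*)z=0,\qquad \sum_i\ell_i^2\,|\nabla_{a_i}W(z,a^*)|^2=\frac{k\kappa^2}{(n-2)(n-1)^2}.$$

**(III)** *Every limit point of $a(t)$ is exceptional, and $t^{1/(n-1)}\mu_i(t)\to\infty$.*

**Theorem 3 (converse).** *If $a^*\in\Omega_k$ is not exceptional and $\rho(a^*)\ge0$, then some solution satisfies (B) with $a(t)\to a^*$.*

The case $\rho(a^*)>0$ of Theorem 3 is due to [SWZ]. The case $\rho(a^*)=0$ is new.

**Corollary 4.**

(a) *Both (I) and (II) occur on every domain.*

(b) *A star-shaped domain has no exceptional configuration. For any $\Omega$, the same is true of the parallel domain $\Omega^s$ at signed distance $s$, for almost every small $s$.*

(c) *On a domain without exceptional configurations, the limit configurations of bubbling solutions are exactly those with $\rho\ge0$.*

(d) *On a star-shaped domain, every solution satisfies, for some $C>0$,*
$$\|u(\tau)^p\|_\infty\sim C\,(T-\tau)^{\frac{n+2}4}|\log(T-\tau)|^{\vartheta},\qquad \vartheta\in\Big\{\frac{n+2}{2(n-2)},\ \frac{n+2}{2(n-1)}\Big\}.$$

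Thus the Galaktionov–King rate is not universal, even in a ball. In case (III) we do not prove convergence of the centres or determine the exact rate.

**Method.** A reflection in a sphere shows that all scales are comparable along *one* sequence of times. This combines Ye's reflection argument [Y] with the idea of Schoen's $\sup\times\inf$ inequality (see [LZ]). Whenever the scales are comparable, a point selection in time gives precise modulation equations. These equations then keep the scales comparable forever. Theorem 3 is proved by shooting, using a length estimate of Łojasiewicz type and the sharp Hardy–Littlewood–Sobolev (HLS) inequality.

## 2. Preliminaries

Functions on $\Omega$ are extended by zero. Put $J(w)=\frac12\int|\nabla w|^2-\frac1q\int|w|^q$ and $J_*=J(U)=V_*/n$. For positive $w$ define $f$, $F$ and $D$ by
$$-\Delta w=(1+f)w^p,\qquad F=\|f\|_\infty,\qquad D^2=\int f^2w^q .$$
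For $w=v(t)$ one has
$$p\,\partial_tv=-fv,\qquad \frac d{dt}J(v)=-\frac{D^2}p,\qquad p\,\partial_tf=v^{-q}\operatorname{div}(v^2\nabla f)+(p-1)(1+f)f.\tag{2.1}$$

We use the comparison and $L^1$ contraction principles for (1.1), and the following results. Numbering refers to the arXiv versions.

**(F1)** At positive times before extinction, $v>0$ in $\Omega$, and $v,f$ are smooth in $t$ and $C^2$ in $x$ up to $\partial\Omega$. The identities (2.1) hold, and integration by parts with the weight $v^2$ gives no boundary term. See [JX1] and [JX2, Lemma 2.2].

**(F2)** $\int v^q\asymp1$, the energy $J(v(t))$ has a finite limit, and $F(t)\to0$ [JX2, Lemma 2.1, Corollary 2.7].

**(F3)** There is $r_0>0$ such that $v$ is bounded on $\{\operatorname{dist}(x,\partial\Omega)<2r_0\}\times[1,\infty)$ [JX2, Proposition 3.2]. We put $K=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge r_0\}$.

**(F4)** Every sequence $t_j\to\infty$ has a subsequence along which $v(t_j)=v_\infty+\sum_{i=1}^kU_{a_i,\lambda_i}+o(1)$ in $\dot H^1(\mathbb R^n)$. Here $v_\infty\ge0$ is a steady state, $a_i\in K$, $\lambda_i\to0$, $\lim J(v)=J(v_\infty)+kJ_*$, and
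$$\frac{\lambda_i}{\lambda_l}+\frac{\lambda_l}{\lambda_i}+\frac{|a_i-a_l|^2}{\lambda_i\lambda_l}\to\infty\qquad(i\neq l).$$
This is [JX2, Proposition 3.3], which rests on [St].

**(F5)** If $\liminf_{t\to\infty}\|v(t)\|_\infty<\infty$, then (S) holds [JX3, Propositions 2.1, 2.2 and 3.4].

We also use the standard bounds $0<G\le\Gamma$ and $|\nabla_xG|\le C|x-y|^{1-n}$. For $x$ in a compact subset of $\Omega$ one has $G(x,y)\ge c\operatorname{dist}(y,\partial\Omega)$, and $G\ge c\Gamma$ if $y$ also lies in a compact subset.

**Lemma 2.1.** *If $F\le1$ on $(t-1,t]$, then $F(t)^2\le C(n)\int_{t-1}^tD^2$.*

*Proof.* The Euclidean Sobolev inequality gives
$$c\Big(\int|\phi|^qv^q\Big)^{2/q}\le\int|\nabla(\phi v)|^2=\int v^2|\nabla\phi|^2+\int(1+f)\phi^2v^q .$$
For $s\ge2$, (2.1) gives
$$\frac d{dt}\int|f|^sv^q+\frac2p\int v^2\big|\nabla|f|^{s/2}\big|^2\le Cs\int|f|^sv^q .$$
Moser's iteration applied to these two inequalities proves the lemma. ∎

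## 3. Elliptic estimates

We suppress the index of sequences. A *separated bubbling sequence* consists of functions $w\in C^2(\overline\Omega)$, positive in $\Omega$ and zero on $\partial\Omega$, and bubbles $U_i=U_{a_i,\lambda_i}$, $1\le i\le k$, with centres in a fixed compact subset of $\Omega$, such that
$$|f|\le1,\qquad \Big\|w-\sum U_i\Big\|_q\to0,\qquad \delta:=\lambda/d\to0 .$$
Here $\lambda=\max\lambda_i$, and $d$ is the least of the numbers $|a_i-a_l|$ ($i\ne l$) and $\operatorname{dist}(a_i,\partial\Omega)$. The scales need not be comparable, and $d$ may tend to zero. We write
$$g=-\Delta w,\qquad B_i=B(a_i,d/4),\qquad \zeta=\lambda^\alpha d^{2-n}.$$

**Lemma 3.1.** *Along such a sequence, $\lambda_i^\alpha w(a_i+\lambda_i\,\cdot)\to U$ in $C^1_{\rm loc}$, and eventually*
$$w\le4\sum U_i,\qquad|\nabla w|\le C\sum\frac{U_i}{\lambda_i+|x-a_i|}.\tag{3.1}$$
*If $F\to0$, then $w/\sum PU_i\to1$ uniformly in $\Omega$.*

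*Proof.* The rescaled functions converge to $U$ in $L^q_{\rm loc}$. Their $q$-th powers are therefore locally equi-integrable. The Brezis–Kato argument [BK] bounds them locally, and elliptic estimates give $C^1_{\rm loc}$ convergence.

For $L\ge1$ put $T_i=U_i^p\mathbf 1_{\{|x-a_i|>L\lambda_i\}}$. Newton's formula for radial potentials gives
$$\Gamma*T_i\le CL^{-2}U_i.\tag{3.2}$$
Let $\mathcal O=\Omega\setminus\bigcup B(a_i,L\lambda_i)$ and $\bar w=4\sum U_i$. For fixed $L$ we eventually have $g\le3U_i^p$ on $B(a_i,L\lambda_i)$. Hence
$$w\le3\sum U_i+2\Gamma*(w^p\mathbf 1_{\mathcal O}).$$
For large $L$, (3.2) gives $2\Gamma*(\bar w^p\mathbf 1_{\mathcal O})\le\sum U_i$. Subtracting,
$$(w-\bar w)_+\le2p\,\Gamma*\big(w^{p-1}\mathbf 1_{\mathcal O}(w-\bar w)_+\big).$$
By HLS, $\|(w-\bar w)_+\|_q\le C\|w\|_{L^q(\mathcal O)}^{p-1}\|(w-\bar w)_+\|_q$. If $L$ is large, the factor on the right is eventually less than one, so $w\le\bar w$. The gradient bound follows from $|\nabla w|\le C|x|^{1-n}*\sum U_i^p$.

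If $F\to0$, then for each $L$,
$$\Big|g-\sum U_i^p\Big|\le o(1)\sum U_i^p+C\sum T_i .$$
It therefore suffices to show that eventually $GT_i\le CL^{-2}PU_i$. On compact subsets of $\Omega$ this follows from (3.2), since $PU_i\ge cU_i$ there. Near $\partial\Omega$ it follows from $PU_i\ge c\lambda_i^\alpha\operatorname{dist}(\cdot,\partial\Omega)$ and $|\nabla GT_i|\le C(L^{-2}+\lambda_i^2)\lambda_i^\alpha$. ∎

By (3.1), $w\le C(U_i+\zeta)$ on $B_i$, and
$$\int_{B_i}\Big(\frac{|x-a_i|}d\Big)^sg\le C\lambda^\alpha\delta^s\quad(0\le s\le\tfrac32),\qquad \int_{B_i}(U_i+\zeta)^{p-1}\zeta^2\le C\delta^{n-1}.\tag{3.3}$$
The second bound uses $\int_{B_i}U_i^{p-1}\le C\lambda_id^{n-3}$.

Given numbers $m_i>0$, put $Y_i=m_i(M(a)m)_i$, so that $\sum Y_i=2W$. Put also
$$\omega=\delta^{3/2}+\lambda^{-\alpha}\sum_i\Big(\Big|m_i-\int_{B_i}g\Big|+\frac1d\Big|\int_{B_i}(x-a_i)g\Big|\Big).$$

**Lemma 3.2.** *If $\omega$ is bounded, then*
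$$\begin{aligned}\int_{B_i}fw^p\big((x-a_i)\cdot\nabla w+\alpha w\big)&=-\alpha Y_i+O(\delta^{n-2}\omega),\\ \lambda_i\int_{B_i}fw^p\,\nabla w&=-\lambda_i\nabla_{a_i}W+O(\delta^{n-1}\omega).\end{aligned}\tag{3.4}$$
*For the choice $m_i=\int_{B_i}g$ we have $\omega\le C\delta$ and*
$$J(w)=kJ_*+W(m,a)+O(D^2+\delta^{n-1}).\tag{3.5}$$

*Proof.* **The far field.** Put $w_m=\sum m_lG(\cdot,a_l)$. We claim that
$$|w-w_m|+d\,|\nabla(w-w_m)|\le C\zeta\omega\quad\text{on }\partial B_i.\tag{3.6}$$
Outside the balls $B(a_l,d/8)$ we have $g\le C\lambda^{\alpha+2}\sum|x-a_l|^{-n-2}$. This part of $g$ has mass $O(\lambda^\alpha\delta^2)$. Its Green potential is $O(\zeta\delta^2)$, with gradient $O(\zeta\delta^2/d)$. On $B(a_l,d/8)$, expand $G(x,\cdot)$ and $\nabla_xG(x,\cdot)$ to first order at $a_l$, and bound the remainder by (3.3) with $s=\frac32$. This proves (3.6).

**Pohozaev identities.** For a field $X(x)=sx+x_0$ put $L_Xw=X\cdot\nabla w+s\alpha w$. Then
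$$\int_B(-\Delta w)L_Xw=\mathcal P_X(w;\partial B):=\int_{\partial B}\Big(\tfrac12|\nabla w|^2X\cdot\nu-\partial_\nu w\,L_Xw\Big),$$
and $\int_Bw^pL_Xw=\frac1q\int_{\partial B}w^qX\cdot\nu$.

In $B_i$ write $w_m=m_i\Gamma(\cdot-a_i)+h$ with $h$ harmonic. The form $\mathcal P_X$ vanishes on $\Gamma(\cdot-a_i)$, because its value is independent of the radius and tends to zero as the radius tends to infinity. Now replace the point mass at $a_i$ by a small radial mollifier. This leaves $w_m$ unchanged near $\partial B_i$. Since $L_Xh$ is harmonic, the mean value property gives
$$\mathcal P_X(w_m;\partial B_i)=m_iL_Xh(a_i)=-s\alpha Y_i-X(a_i)\cdot\nabla_{a_i}W.\tag{3.7}$$
Since $fw^p=-\Delta w-w^p$, (3.4) follows from (3.6) and (3.7) by taking $X=x-a_i$ and $X$ constant.

**The energy.** Take $m_i=\int_{B_i}g$. Then $\omega\le C\delta$ by (3.3). Put $w_i=\Gamma*(g\mathbf 1_{B_i})$, and put $h_i=w-w_i$ on $B_i$. The same splitting of $g$ gives
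$$|h_i|+d|\nabla h_i|\le C\zeta\ \text{ on }B_i,\qquad h_i(a_i)=-(Mm)_i+O(\zeta\delta).$$
Hence $\int_{B_i}gh_i=-Y_i+O(\delta^{n-1})$.

Outside $B_i$ we have $w_i\le C\lambda^\alpha|x-a_i|^{2-n}$. So the integrals of $w_i^q$ outside $B_i$, and of $w^q$ outside $\bigcup B_l$, are $O(\delta^n)$. Taylor's formula and (3.3) give
$$\int|\nabla w|^2=\sum_i\Big(\int|\nabla w_i|^2+\int_{B_i}gh_i\Big)+O(\delta^n),$$
$$\frac1q\int w^q=\sum_i\Big(\frac1q\int w_i^q+\int_{B_i}w^ph_i\Big)+O(\delta^{n-1}).$$
Also $|\int_{B_i}(g-w^p)h_i|\le CD\delta^{(n-1)/2}$, by Cauchy–Schwarz and (3.3). Therefore
$$J(w)=\sum J(w_i)+W+O(D^2+\delta^{n-1}).$$

It remains to estimate $J(w_i)$. We have
$$-\Delta w_i-w_i^p=(fw^p+w^p-w_i^p)\mathbf 1_{B_i}-w_i^p\mathbf 1_{\mathbb R^n\setminus B_i}.$$
By Hölder's inequality and (3.3), its $L^{2n/(n+2)}$ norm is $O(D+\delta^{(n-1)/2})$. Moreover $w_i-U_i\to0$ in $L^q$, and its Laplacian is bounded in the dual space. Hence $w_i-U_i\to0$ in $\dot H^1$.

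Write $w_i=\tilde U+\phi$, where $\tilde U$ is the nearest bubble in $\dot H^1$. The Hessian $J''(\tilde U)$ is the identity minus a compact operator, and its kernel is the tangent space to the family of bubbles [BE]. Since $\phi$ is small and orthogonal to this kernel, $\|\phi\|_{\dot H^1}\le C\|J'(w_i)\|_{\dot H^{-1}}$. Thus
$$|J(w_i)-J_*|\le C\|\phi\|_{\dot H^1}^2\le C(D^2+\delta^{n-1}).\qquad∎$$

## 4. A Harnack inequality along a sequence of times

In Sections 4–6 we assume that (S) fails. By (F5), $\|v(t)\|_\infty\to\infty$. Fix $t_0\ge1$ such that $F\le\frac12$ on $[t_0,\infty)$. Put
$$I(t)=\int_\Omega v^p,\qquad Q(t)=\|v(t)\|_\infty\,I(t).$$

**Lemma 4.1.** $\liminf_{t\to\infty}Q(t)<\infty$.

*Proof.* Write $d_\Omega=\operatorname{dist}(\cdot,\partial\Omega)$. By (F3), $I\le C\int d_\Omega v^p+C\int v$. Also $\int v=\int(G1)(1+f)v^p\le C\int d_\Omega v^p$. The lower bound for $G$ therefore gives
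$$v(x,t)\ge cI(t)\qquad(x\in K,\ t\ge t_0).\tag{4.1}$$

For $d_\Omega(x)\ge2r_0$ and $\ell<r_0$, consider the Kelvin transform
$$v^{x,\ell}(y,t)=\Big(\frac\ell{|y-x|}\Big)^{n-2}v\Big(x+\frac{\ell^2(y-x)}{|y-x|^2},t\Big)$$
on the annulus $\Sigma=\{\ell\le|y-x|\le r_0\}\subset K$. It solves the same equation as $v$, and it equals $v$ on the inner sphere.

There is $\ell_0>0$, independent of $x$, such that $v^{x,\ell}(t_0)\le v(t_0)$ on $\Sigma$ for all $\ell\le\ell_0$. Indeed, $v(t_0)$ is positive and $C^1$ on $K$. So there is $r_1>0$ such that $r\mapsto r^\alpha v(x+r\theta,t_0)$ is increasing on $(0,r_1]$ for every unit vector $\theta$. This gives the inequality where $|y-x|\le r_1$. Elsewhere $v^{x,\ell}(t_0)\le C\ell^{n-2}$, which suffices for small $\ell$.

Since $I$ is bounded, $\|v\|_\infty/I\to\infty$. Choose $t_j\to\infty$ such that this quotient attains its maximum over $[t_0,t_j]$ at $t_j$. Suppose that $Q(t_j)\to\infty$.

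Let $x_j$ be a maximum point of $v(t_j)$. By (F3), $d_\Omega(x_j)\ge2r_0$ for large $j$. Define $\lambda_j$ by $U(0)\lambda_j^{-\alpha}=\|v(t_j)\|_\infty$, and take $x=x_j$, $\ell=2\lambda_j$. On the outer sphere, for $t_0\le t\le t_j$, (4.1) gives
$$\frac{v^{x,\ell}}v\le C\lambda_j^{n-2}\frac{\|v(t)\|_\infty}{I(t)}\le C\lambda_j^{n-2}\frac{\|v(t_j)\|_\infty}{I(t_j)}\le\frac{C}{Q(t_j)}\to0 .$$
Both functions are positive classical solutions on $\Sigma\times[t_0,t_j]$. The comparison principle gives $v^{x,\ell}(t_j)\le v(t_j)$ on $\Sigma$.

By (F2), elliptic estimates and the classification in [CGS], $\lambda_j^\alpha v(x_j+\lambda_j\,\cdot,t_j)\to U$ locally uniformly. The Kelvin transform of $U$ in the sphere of radius $2$ is $U_{0,4}$. We conclude that $U_{0,4}\le U$ on $\{|y|\ge2\}$. This is false, since $U_{0,4}/U\to4^\alpha$ at infinity. ∎

## 5. Modulation equations and proof of Theorem 1

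Put $Z_0=y\cdot\nabla U+\alpha U$ and $Z_\nu=\partial_\nu U$ for $1\le\nu\le n$. Under stereographic projection, the functions $Z_\nu/(\alpha U)$ are, up to sign, the coordinate functions of $\mathbb S^n$. Hence $p\int U^{p-1}Z_\nu Z_{\nu'}=\kappa\,\delta_{\nu\nu'}$.

**Lemma 5.1.** *Let $t_j\to\infty$ with $Q(t_j)\le\Lambda$. Along a subsequence, $v(t_j)$ is a separated bubbling sequence with $k=\lim J(v)/J_*$, $a_i\in K$ and $(\lambda_i/\lambda_l)^\alpha\le C(n)\Lambda$. Moreover $D(t_j)>0$, $F(t_j)\le CD(t_j)$, and locally uniformly*
$$\frac{f(a_i+\lambda_iy,t_j)}{D(t_j)}\to p\sum_{\nu=0}^nc_{i\nu}\frac{Z_\nu}U,\qquad\text{where } p\kappa\sum_{i,\nu}c_{i\nu}^2=1.\tag{5.1}$$

*Proof.* Apply (F4). Since $I(t_j)\to0$, we have $v_\infty=0$, and then $k\ge1$ by (F2). Each bubble forces $\|v\|_\infty\ge c\lambda_i^{-\alpha}$ and $I\ge c\lambda_i^\alpha$. This bounds the ratios of the scales. The last property in (F4) now gives $\delta\to0$.

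Put $\sigma=\frac{p-1}{2p}$, and let $s_j\ge t_0$ maximize $e^{-\sigma|s-t_j|}D(s)$. Then $D(s_j)>0$, because $v$ is not stationary. By maximality and Lemma 2.1, for $t\ge t_0+1$,
$$D(t)\le D(s_j)e^{\sigma(|t-t_j|-|s_j-t_j|)},\qquad F(t)\le CD(s_j)e^{\sigma(|t-t_j|-|s_j-t_j|)}.\tag{5.2}$$
The exponent is at most $\sigma|t-s_j|$. It equals $-\sigma|t-s_j|$ when $t$ lies between $s_j$ and $t_j$.

Consequently $|\int_{s_j}^{t_j}F|\le C$. Since $|\partial_t\log v|\le F$, we get $\|v(s_j)\|_\infty\to\infty$, and so $s_j\to\infty$. Then $|\int_{s_j}^{t_j}F|\le CD(s_j)\to0$. It follows that $v(s_j+t)/v(t_j)\to1$ uniformly in $\Omega$, for $t$ in bounded intervals. By elliptic estimates, the rescalings of $v(s_j+t)$ at $(a_i,\lambda_i)$ converge to $U$ in $C^1_{\rm loc}$, uniformly for such $t$.

The functions $f(a_i+\lambda_iy,s_j+t)/D(s_j)$ are bounded by $Ce^{\sigma|t|}$. By (2.1) and interior parabolic estimates, a subsequence converges locally uniformly on $\mathbb R^n\times\mathbb R$ to a solution of
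$$p\,\partial_t\phi_i=U^{-q}\operatorname{div}(U^2\nabla\phi_i)+(p-1)\phi_i,\qquad|\phi_i|\le Ce^{\sigma|t|}.$$
On the unit sphere this equation reads $\partial_t\phi_i=2\sigma(\frac1n\Delta_{\mathbb S^n}+1)\phi_i$. The singularity at the pole is removable, because $\phi_i$ is bounded on bounded time intervals.

The component of $\phi_i$ in the spherical harmonics of degree $l$ is proportional to $\exp\big(2\sigma(1-\frac{l(l+n-1)}n)t\big)$. The growth bound in both time directions forces it to vanish unless $l=1$. So $\phi_i$ is a time-independent first harmonic.

Since $v(s_j+t)-\sum U_i\to0$ in $L^q$, we obtain
$$D(s_j+t)^2/D(s_j)^2\to\sum_i\int\phi_i^2U^q$$
locally uniformly in $t$. Taking $t=0$ shows that this limit is $1$. Suppose $|s_j-t_j|\ge\eta>0$ along a subsequence. At distance $\eta$ from $s_j$ in the direction of $t_j$, (5.2) gives $D\le e^{-\sigma\eta}D(s_j)$, a contradiction. Hence $s_j-t_j\to0$ and $D(t_j)/D(s_j)\to1$. The remaining assertions follow. ∎

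Write $c_i=(c_{i1},\dots,c_{in})$. Inserting (5.1) into (3.4), and using dominated convergence with (3.1), we get
$$\begin{aligned}\kappa Dc_{i0}&=-\alpha Y_i+o(D)+O(\delta^{n-2}\omega),\\ \kappa Dc_i&=-\lambda_i\nabla_{a_i}W+o(D)+O(\delta^{n-1}\omega).\end{aligned}\tag{5.3}$$

**Lemma 5.2.** *There is $d_\Lambda>0$ such that every sequence obtained in Lemma 5.1 eventually satisfies $d\ge d_\Lambda$. Moreover, with $m_i=\int_{B_i}g$, we have $W\ge-o(\lambda^{n-2})$.*

*Proof.* We have $|Y_i|+\lambda_i|\nabla_{a_i}W|\le C\delta^{n-2}$. By (5.3) and the normalization in (5.1), $D\le C\delta^{n-2}$. Since $J(v)$ decreases to $kJ_*$, (3.5) gives $W\ge-o(\delta^{n-2})$.

If $d\to0$, then $d$ is the distance between two centres. In that case
$$W\le C\lambda^{n-2}-c\delta^{n-2}\le-\tfrac c2\delta^{n-2},$$
a contradiction. A diagonal argument makes the lower bound on $d$ independent of the sequence. ∎

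**Choice of parameters.** Put $r=d_\Lambda/10$. Fix a smooth radial cutoff $\chi$ that equals $1$ on $B(0,r)$ and is supported in $B(0,2r)$. For large $t$ with $Q(t)\le\Lambda$, consider the map
$$b\mapsto\frac{\int\chi(x-b)\,x\,v^p}{\int\chi(x-b)\,v^p}$$
on the ball of radius $r/2$ about a bubble centre. By Lemma 3.1, its values lie within $o(\lambda)$ of that centre, and its Lipschitz constant is $O(\lambda^2)$.

Let $a_i(t)$ be its unique fixed point, and define $m_i(t)$ and $\mu_i(t)$ by
$$m_i=\int\chi(x-a_i)v^p=A\mu_i^\alpha,\qquad\text{noting that}\quad\int\chi(x-a_i)(x-a_i)v^p=0.\tag{5.4}$$
Up to labelling, these parameters are determined by $v(t)$. They are $C^1$ in $t$ by the implicit function theorem. Since $\mu_i/\lambda_i\to1$, we may use $(a_i,\mu_i)$ as the bubble parameters in all the preceding statements.

Let $\mu$ be the geometric mean of the $\mu_i$, and put $N=|Y|+\mu^{n-1}$.

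**Proposition 5.3.** *As $t\to\infty$ within $\{Q\le\Lambda\}$,*
$$\kappa\frac{\dot\mu_i}{\mu_i}=-\alpha Y_i+o(N),\qquad\kappa\frac{\dot a_i}{\mu_i}=-\mu_i\nabla_{a_i}W+o(N),\qquad W\ge-o(|m|^2).\tag{5.5}$$

*Proof.* It suffices to argue along the subsequences of Lemma 5.1. The last assertion follows from Lemma 5.2.

By (5.4) and (3.1), $\omega\le C(F+\mu^{3/2})\le C(D+\mu^{3/2})$. So all errors in (5.3) are $o(D+\mu^{n-1})$. This first gives $D\le CN$, and then shows that these errors are $o(N)$.

Differentiating (5.4), with $\partial_tv^p=-fv^p$, gives
$$\dot m_i=-\int\chi fv^p+O(\mu^{\alpha+2}|\dot a_i|),\qquad m_i\dot a_i=-\int(x-a_i)\,\chi fv^p+O(\mu^{\alpha+2}|\dot a_i|),$$
where $\chi=\chi(x-a_i)$. We have
$$p\int U^{p-1}Z_0=-\alpha A,\qquad p\int y_\nu U^{p-1}Z_\nu=-A\quad(1\le\nu\le n),$$
and the other zeroth and first moments vanish by parity. Since $(1+|y|)U^p$ is integrable, (5.1) and dominated convergence yield
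$$\dot\mu_i/\mu_i=Dc_{i0}+o(D),\qquad\dot a_i/\mu_i=Dc_i+o(D).$$
Combining this with (5.3) proves (5.5). ∎

**Proof of Theorem 1.** We show that $Q$ is bounded. Put $\beta=\alpha^2/\kappa$, $m_-=\min m_i$, $m_+=\max m_i$ and
$$P=\sum_i\log(m_i/m_-).$$
By Lemma 3.1, $Q=(1+o(1))AU(0)\sum m_i/m_-$ within $\{Q\le\Lambda\}$. So at late times in this set,
$$C_1^{-1}e^{P/k}\le Q\le C_1e^P,$$
where $C_1$ is independent of $\Lambda$.

Choose $C_2,c_2>0$ with $H\le C_2$ and $G\ge c_2$ on $K\times K$. By Lemma 4.1 we can choose $C_0>\liminf Q$. Fix $P_0>0$ with
$$e^{P_0/k}>\max(C_0C_1,\,2C_2/c_2),$$
and only then fix $\Lambda>\max(C_0,C_1e^{P_0})$.

Suppose that $t$ is large, $Q(t)\le\Lambda$ and $P(t)\ge P_0$. Then $m_+\ge(2C_2/c_2)m_-$. Every index with $m_i=m_-$ satisfies
$$Y_i\le m_-(C_2m_--c_2m_+)\le-\tfrac12c_2m_-m_+ .$$
By (5.5), the right derivative of $P$ is at most
$$-2\beta W-\tfrac12k\beta c_2m_-m_++o(|m|^2)<0 .$$
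Here we used $W\ge-o(|m|^2)$ and $m_-\asymp|m|$, with constants depending on $\Lambda$.

Start at a sufficiently late time with $Q\le C_0$, so that $P<P_0$. Then $P\le P_0$ for as long as $Q\le\Lambda$. This gives $Q\le C_1e^{P_0}<\Lambda$. By continuity, $Q<\Lambda$ at all later times.

Lemmas 5.1, 5.2 and 3.1 now give (B). ∎

## 6. Proof of Theorem 2

The system (5.5) now holds for all large $t$, and $a(t)$ stays in a compact subset of $\Omega_k$. Let $\mathcal A$ be its set of limit points. We have $m_i\asymp|m|$, $|m|^2\asymp\mu^{n-2}$ and $N\le C|m|^2$. With $\gamma=\frac{n-2}{k\kappa}$,
$$\frac{\dot m_i}{m_i}=-\beta Y_i+o(N),\qquad\frac{\dot\mu}\mu=-\gamma W+o(N),\qquad|\dot a|\le C\mu N.\tag{6.1}$$

We use the following elementary observation twice.

**(T)** *Suppose $a^*\in\mathcal A$, $\Psi(t)\to0$, and $|\dot a|\le-C\dot\Psi$ whenever $t$ is large and $a(t)$ is near $a^*$. Then $a(t)\to a^*$, and $|a(t)-a^*|\le C\Psi(t)$ for large $t$.*

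Indeed, a late trajectory that starts close to $a^*$ does not have enough length to leave the neighbourhood.

**Step 1: some $a^*\in\mathcal A$ has $\rho(a^*)>0$.** Near $a^*$ we have $W\asymp|m|^2$. Hence $-\dot\mu\asymp\mu^{n-1}$ and $|\dot a|\le-C\dot\mu$. By (T), $a\to a^*$, and then $\mu\asymp t^{-1/(n-2)}$.

The vector $z=t^{1/2}m$ stays in a compact subset of $(0,\infty)^k$. Consider the strictly convex function
$$\Phi(z)=\beta W(z,a^*)-\tfrac12\sum\log z_i,$$
which, up to normalization, also appears in [SWZ]. By (6.1),
$$t\frac d{dt}\Phi(z)=-\sum(z_i\partial_i\Phi)^2+o(1).$$
So $z$ converges to the unique critical point of $\Phi$. This is (I).

From now on, assume that $\rho\le0$ on $\mathcal A$.

**Step 2: $\rho(a)\to0$ and $m/|m|-e(a)\to0$.** Use the time $s$ defined by $ds=|m|^2dt$, and denote $s$-derivatives by primes. Since $(\log\mu)'$ is bounded and $\mu\to0$, we have $s\to\infty$. Also $a'=o(1)$. With $e=e(a(t))$, put
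$$\mathcal L=\log\Big(\frac1k\sum\frac{e_i}{m_i}\Big)-\frac1k\sum\log\frac{e_i}{m_i}.$$
This function is bounded and nonnegative. It vanishes only when $m/|m|=e$, and $\mathcal L\le C\big|m/|m|-e\big|^2$. Since $e\cdot Mm=\rho\,e\cdot m$, (6.1) gives
$$\mathcal L'=\beta\rho\,\frac{e\cdot m}{|m|^2\sum e_i/m_i}-\frac{2\beta W}{k|m|^2}+o(1).$$
The coefficient of $\rho$ lies between two positive constants.

Suppose that $\rho<0$ at some point of $\mathcal A$. Since $a'=o(1)$ and $W\ge-o(|m|^2)$, we would have $\mathcal L'\le-c$ on arbitrarily long $s$-intervals. This contradicts boundedness. Hence $\rho(a(t))\to0$. In particular $k\ge2$.

The spectral gap of $M$ now gives $W/|m|^2\ge c\mathcal L-o(1)$. Thus $\mathcal L'\le-c\mathcal L+o(1)$, and $\mathcal L\to0$. Consequently $N=o(|m|^2)$.

**Step 3: $Y_i=2W/k+o(N)$.** This is an argument of Merle–Zaag type [MZ]. Write $Y=\frac{2W}k\mathbf 1+Y^\perp$, where $\mathbf 1=(1,\dots,1)$. Put $\mathcal B_{il}=m_iM_{il}m_l/|m|^2$. Differentiating $Y$, and using (6.1) and $N=o(|m|^2)$, we get
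$$Y'=-\beta\mathcal BY+o(N).$$
By Step 2, every limit of $\mathcal B$ is positive semidefinite with kernel $\mathbb R\mathbf 1$.

Put $X_1=|Y^\perp|^2$ and $X_2=W^2+\mu^{2n-2}$. Then $X_1+X_2\asymp N^2$, and
$$X_1'\le-cX_1+o(N^2),\qquad X_2'=o(N^2).$$
The ratio $r=X_1/(X_1+X_2)$ satisfies $r'\le-cr(1-r)+o(1)$, so it tends to $0$ or to $1$. If it tended to $1$, then $X_1$ would decay exponentially in $s$, while eventually $X_1\ge\mu^{2n-2}$. This is impossible because $(\log\mu)'=o(1)$. Hence $r\to0$, which is the claim.

**Step 4: the reduced system.** Put $\xi=W/\mu^{n-1}$. By Step 3, $N\asymp\mu^{n-1}(1+|\xi|)$. Define $\Theta\ge0$ by
$$\gamma\Theta^2\mu^{2n-2}=\kappa^{-1}\sum\mu_i^2|\nabla_{a_i}W|^2.\tag{6.2}$$
We have $(\nabla_aW)(e(a),a)=\frac12\nabla\rho(a)$. So by Step 2, $\Theta=\Theta_0(a(t))+o(1)$, where $\Theta_0$ is continuous and vanishes exactly where $\nabla\rho$ does.

By (5.5) and Step 3,
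$$\dot W=-\beta|Y|^2-\gamma\Theta^2\mu^{2n-2}+o(N^2)=-(n-2)\gamma W^2-\gamma\Theta^2\mu^{2n-2}+o(N^2).$$
Together with (6.1), this gives
$$\begin{gathered}\dot\xi=\gamma\mu^{n-1}\big(\xi^2-\Theta^2+o(1+\xi^2)\big),\\ \dot\mu=-\gamma\mu^n\big(\xi+o(1+|\xi|)\big),\qquad|\dot a|\le C\mu^n(1+|\xi|).\end{gathered}\tag{6.3}$$
Finally, the identity $\sum e_iY_i/m_i=\rho\,e\cdot m$ and Step 3 give $|W|\le C|\rho||m|^2+o(N)$. Therefore
$$|\xi|\le C|\rho(a)|/\mu+o(1).\tag{6.4}$$

**Step 5: some $a^*\in\mathcal A$ has $\nabla\rho(a^*)\ne0$.** Put $\Psi=\mu\xi/\sqrt{1+\xi^2}$. By (6.3),
$$\dot\Psi=-\gamma\mu^n\Big(\frac{\xi^4+\Theta^2}{(1+\xi^2)^{3/2}}+o(1+|\xi|)\Big).$$
Near $a^*$ this is at most $-c\mu^n(1+|\xi|)$. By (T), $a\to a^*$ and $|a-a^*|\le C\Psi\le C\mu$. In particular $\xi\ge0$ for large $t$, and $\xi$ is bounded by (6.4).

The time $\int\gamma\mu^{n-1}dt$ tends to infinity, because $\log\mu\to-\infty$. In this time, the derivative of $\xi$ is $\xi^2-\Theta_0(a^*)^2+o(1)$. A bounded nonnegative solution of this equation must converge to $\Theta_0(a^*)>0$. Therefore
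$$t\mu^{n-1}\to\frac1{(n-1)\gamma\,\Theta_0(a^*)}.$$
Together with Step 2 and (6.2), this gives (II).

**Step 6: $\nabla\rho=0$ on $\mathcal A$.** Then $\Theta\to0$. Suppose that $\xi\ge\eta>0$ at arbitrarily late times. By (6.3), eventually $\xi\ge\eta$ at all times, and $|\dot a|\le-C\dot\mu$. Hence $|\frac d{dt}\rho(a)|=o(|\dot\mu|)$. Integrating to infinity gives $\rho(a)=o(\mu)$, which contradicts (6.4).

Thus $\limsup\xi\le0$. By (6.3), $\limsup\frac d{dt}\mu^{1-n}\le0$, so $t\mu^{n-1}\to\infty$. This is (III). ∎

## 7. Proof of Theorem 3

Fix balls $B_i^*$ centred at $a_i^*$, with disjoint closures in $\Omega$. At $a=a^*$, the system
$$m_i(M(a)m)_i=0,\qquad\nabla_{a_i}W(m,a)=0\qquad(1\le i\le k)\tag{7.1}$$
has no solution $m\ne0$. Indeed, since $M(a^*)\ge0$, the first equations force $\rho(a^*)=0$ and $m\parallel e(a^*)$. The second then force $\nabla\rho(a^*)=0$. By compactness and homogeneity, (7.1) also has no nonzero solution for $a$ in a small closed cube $\mathcal Q\subset\prod B_i^*$ centred at $a^*$.

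For a positive function $w$, define local volumes, centres and a width by
$$V_i=\int_{B_i^*}w^q,\qquad\bar x_i=\frac1{V_i}\int_{B_i^*}x\,w^q,\qquad R=\sum_i\int_{B_i^*}|x-\bar x_i|\,w^q.$$

**Step 1: a gradient inequality.** Consider a separated bubbling sequence with $k$ bubbles whose configuration converges to a point of $\mathcal Q$. By Lemma 3.1, $V_i\to V_*$, $|\bar x-a|\le C\lambda$ and $R\asymp\lambda$. We claim that
$$\lambda^{n-1}+|J(w)-kJ_*|\le CD.\tag{7.2}$$

Take $m_i=\int_{B_i}g=A\lambda_i^\alpha+o(\lambda^\alpha)$. The left sides of (3.4) are $O(D)$, by Cauchy–Schwarz and (3.1). Therefore
$$|Y_i|\le C(D+\lambda^{n-1}),\qquad\lambda_i|\nabla_{a_i}W|\le C(D+\lambda^n).$$
If $D=o(\lambda^{n-1})$ along a subsequence, a limit of $m/\lambda^\alpha$ would be a nonzero solution of (7.1). (For an index whose limit component is zero, both equations hold trivially.) Hence $\lambda^{n-1}\le CD$. It follows that $|W|\le CD$, and (3.5) gives (7.2).

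**Step 2: initial data.** Let $\chi$ be a smooth radial cutoff equal to $1$ near the origin. For $\pi=(\theta,b)\in\Pi=[\frac12,2]^k\times\mathcal Q$ and small $\epsilon>0$, put
$$v_0=G\Big(\sum_i\theta_i\,\chi\Big(\frac{\cdot-b_i}{\sqrt\epsilon}\Big)U_{b_i,\epsilon}^p\Big).$$
In Steps 2–4, $o(1)$ refers to $\epsilon\to0$ and is uniform in $\pi$. We have $v_0-\sum\theta_iU_{b_i,\epsilon}\to0$ in $\dot H^1$. By (3.2), $v_0=(\theta_i+o(1))U_{b_i,\epsilon}$ on the support of the $i$-th cutoff.

Solve (1.1) with $u_0=v_0$. Define $v$ by (1.2) with $T$ replaced by $\frac{n+2}4$, so that $v(0)=v_0$. Put $E=J(v)-kJ_*$, and let $t_*(\pi)\in[0,\infty]$ be the first time at which $E\le0$. We have
$$E(0)=\sum(J(\theta_iU)-J_*)+o(1).$$
So $E(0)\le o(1)$, and $t_*=0$ if some $\theta_i\in\{\frac12,2\}$.

Suppose that $t_*>0$. Then $\theta_i=1+o(1)$ for all $i$, and so $0\le-\Delta u_0\le K_0u_0^p$ with $K_0=1+o(1)$. We use the scaling argument of Bénilan and Crandall [BC]. Put $\varphi(h)=(1-\frac{p-1}pK_0h)^{1/(p-1)}$. Comparison gives $\varphi(h)u_0\le u(h)\le u_0$, and hence
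$$\varphi(h)\,u\big(\varphi(h)^{1-p}\tau\big)\le u(\tau+h)\le u(\tau).$$
Differentiating at $h=0$ gives
$$0\le-\frac{p\,u_\tau}u\le\frac{K_0}{1-\frac{p-1}pK_0\tau}$$
while the denominator is positive. Since $1+f=(1-\frac{p-1}p\tau)(-p\,u_\tau/u)$, we get $F\le1$ for $0\le t\le2$.

Lemma 2.1, the energy identity and continuity now give
$$F\le1\ \text{ on }[0,t_*],\qquad F^2\le CE(0)=o(1)\ \text{ for }1\le t\le t_*.\tag{7.3}$$
No extinction can occur while $F\le1$, because $|\partial_t\log v|\le F$.

**Step 3: confinement.** Choose $\eta_\epsilon\to0$ so slowly that $|\bar x-b|+R+E_+^{1/(n-1)}=o(\eta_\epsilon)$ at $t=0$. Assume $t_*>0$. Let $t'\le t_*$ be maximal such that
$$V_i\ge V_*/2,\qquad|\bar x-b|+R\le\eta_\epsilon\qquad\text{on }[0,t'].$$

Take any sequence $\epsilon\to0$, with any such parameters and any finite times $t\le t'$. We claim that a subsequence of $v(t)$ is a separated bubbling sequence with $a-b\to0$.

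For $t\le1$, this follows from $\|v(t)^{q/2}-v_0^{q/2}\|_2\le C\int_0^tD=o(1)$. For $t\ge1$, (7.3) shows that $v(t)$ is a nonnegative Palais–Smale sequence at level $kJ_*$, so Struwe's decomposition [St] applies. Since $R\to0$, the weak limit vanishes on $B_1^*$. It is a nonnegative steady state, so it vanishes everywhere. There are therefore exactly $k$ bubbles. At least one concentrates at each point $\lim b_i$, so exactly one does. This proves the claim.

Step 1 therefore applies with uniform constants. By (2.1), Cauchy–Schwarz and (3.1),
$$|\dot{\bar x}|+|\dot R|\le CD\Big(\sum_i\int_{B_i^*}|x-\bar x_i|^2v^q\Big)^{1/2}\le C\lambda D .$$
By (7.2), for $t<t'$,
$$\lambda D\le CD^{1+\frac1{n-1}}\le CD^2E^{\frac1{n-1}-1}=-C'\frac d{dt}E^{\frac1{n-1}}.$$
Hence, for $0\le s\le t\le t'$,
$$|\bar x(t)-\bar x(s)|+|R(t)-R(s)|\le CE(s)^{\frac1{n-1}},\qquad R^{n-1}+E\le CD.\tag{7.4}$$
Also $V_i=V_*+o(1)$. Both conditions defining $t'$ are strictly improved, so $t'=t_*$ for small $\epsilon$.

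**Step 4: shooting.** Fix a horizon $\bar t>0$, and put $t_\pi=\min(t_*(\pi),\bar t)$. For fixed small $\epsilon$, both $t_\pi$ and $v(t_\pi)\in C^1(\overline\Omega)$ are continuous in $\pi$.

To see this, note that (7.3) gives $e^{-\bar t}v_0\le v\le e^{\bar t}v_0$ on $[0,t_\pi]$, with uniform bounds on $\partial_tv$ and $\Delta v$. Continuous dependence in $L^1$ therefore improves to continuous dependence in $C^1$. When $t_\pi>0$, (7.4) bounds $D$ from below on $[0,t_\pi]$, uniformly in $\pi$. So $E$ decreases at a definite rate, and the stopping time is continuous.

Consider the continuous map on $\Pi$ given by
$$\pi\mapsto\Big((V_i-V_*)_{i\le k},\ \ \bar x-a^*-R^{1/2}\nabla\rho(a^*)\Big)\Big|_{t=t_\pi}.$$
On the faces $\theta_i\in\{\frac12,2\}$ we have $t_\pi=0$ and $V_i=\theta_i^qV_*+o(1)$. The second component equals $b-a^*+o(1)$ on all of $\Pi$. By the Poincaré–Miranda theorem, the map has a zero.

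We claim that at such a zero $t_*>\bar t$, provided $\epsilon$ is small independently of $\bar t$. Put $w=v(t_\pi)$. As $\epsilon\to0$, with arbitrary horizons, every sequence of such functions has a subsequence that is a separated bubbling sequence. If $t_\pi>0$, this is Step 3. If $t_\pi=0$, it holds because $V_i=V_*$ forces $\theta_i\to1$.

Put $g_i=w^p\mathbf 1_{B_i^*}$, $\tilde g=\sum g_i$ and $m_i=\int g_i$. Then $|m|\asymp\lambda^\alpha$. From $\int|\nabla(w-G\tilde g)|^2\ge0$ and (3.1),
$$\frac12\int|\nabla w|^2\ge\int w\tilde g-\frac12\int\tilde g\,G\tilde g=kV_*-\frac12\sum_i\int g_i\,(\Gamma*g_i)+W(m,\bar x)+O(\lambda^{n-1}).$$
Since $V_i=V_*$, the function $g_i$ has the same $L^{2n/(n+2)}$ norm as the HLS extremal $U^p$. The sharp HLS inequality [L] gives $\int g_i(\Gamma*g_i)\le V_*$.

Moreover $\int w^q=kV_*+O(\lambda^n)$. Since $\bar x=a^*+R^{1/2}\nabla\rho(a^*)$, the hypothesis on $a^*$ gives $\rho(\bar x)\ge c\lambda^{1/2}$. Therefore
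$$E(t_\pi)\ge W(m,\bar x)-C\lambda^{n-1}\ge c\lambda^{n-3/2}-C\lambda^{n-1}>0 .$$
This proves the claim.

**Step 5: the limit.** Fix such an $\epsilon$ and let $\bar t\to\infty$. A subsequence of the zeros converges to some $\pi\in\Pi$. By the continuity shown in Step 4, $t_*(\pi)=\infty$.

For the zero with horizon $\bar t$ we have $|\bar x(\bar t)-a^*|\le CR(\bar t)^{1/2}$. By (7.4), for $t\le\bar t$,
$$|\bar x(t)-a^*|\le C\big(R(t)+E(t)^{\frac1{n-1}}\big)^{1/2}.$$
This inequality passes to the limit solution, for every $t$.

The limit solution has $\int v^q\asymp1$ for all $t$. So $u$ vanishes exactly at $T=\frac{n+2}4$, and $v$ is its rescaling (1.2). By (F2), $D\to0$. Then (7.4) gives $R\to0$ and $E\to0$, and hence $\bar x\to a^*$. By Theorem 1, the solution satisfies (B) with $k$ bubbles and $a(t)\to a^*$. ∎

## 8. Proof of Corollary 4

(a) For $k=1$ we have $\rho(a)=H(a,a)>0$, so (I) occurs by Theorems 2 and 3.

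For $k=2$ the trace of $M$ is positive. So a simple zero of $\det M$ along a curve is a zero of $\rho$ with $\nabla\rho\neq0$. In the half-space, take two points at height $1$ and at mutual distance $s$. The diagonal entries of $M$ do not depend on $s$, while
$$G=c\big(s^{2-n}-(s^2+4)^{\frac{2-n}2}\big)$$
decreases from $\infty$ to $0$ with nonzero derivative. Thus $\det M$ has a simple zero.

Under dilation about a boundary point, the Green function of $\Omega$ and its regular part converge locally in $C^1$ to those of the half-space. The simple zero therefore persists in $\Omega$. By Theorems 2 and 3, (II) occurs.

(b) Let $\Omega$ be star-shaped about the origin, and suppose that $a$ is exceptional. Then $m=e(a)$ solves (7.1). The function $w_m=\sum m_iG(\cdot,a_i)$ is harmonic away from the points $a_i$. The Pohozaev identity with $X=x$, together with (3.7), gives
$$0=\sum_i\mathcal P_X(w_m;\partial B_i)=\mathcal P_X(w_m;\partial\Omega)=-\frac12\int_{\partial\Omega}|\nabla w_m|^2\,x\cdot\nu .$$
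By Hopf's lemma the right side is negative, a contradiction.

For the parallel domains, the least eigenvalue $\rho(s,a)$ is smooth in $(s,a)$. Hadamard's variational formula gives
$$\partial_s\rho=-\int_{\partial\Omega^s}(\partial_\nu w_e)^2<0 .$$
So $\{\rho=0\}$ is a smooth hypersurface in the $(s,a)$ space. The critical points of the function $s$ on this hypersurface are exactly the exceptional configurations. Sard's theorem, applied for each $k$, proves the assertion.

(c) This follows from Theorems 2 and 3.

(d) By Pohozaev's theorem there is no positive steady state, so (B) holds. By (b), the solution is of type (I) or (II). Finally, $\|v\|_\infty^p\sim U(0)^p(\min\mu_i)^{-(n+2)/2}$, and (1.2) gives the stated rates. ∎
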